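\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{$C^1$ regularity for nonuniformly elliptic equations in the plane with general growth and no ellipticity bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in two dimensions every locally Lipschitz minimizer of $\int F(Du)\,dx$ is of class $C^1$, provided only that $F$ is \emph{strictly convex}. This settles the planar case of a question which goes back to De Silva and Savin; the statement is known to be false in dimension four. If $F$ has $p,q$-growth, with arbitrary $1<p\le q<\infty$, the conclusion holds for every local minimizer. Under a monotonicity condition of power type it extends to Lipschitz solutions of equations with H\"older dependence on $(x,u)$ and right hand side in $L^s$, $s>2$. For autonomous strictly monotone vector fields which are not gradients, singular points can occur, and we prove that there are at most countably many.
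\end{abstract}

\tableofcontents

\bigskip
\emph{Key words}: Nonuniformly elliptic equations, Strictly convex integrals, Continuity of the gradient, $p,q$-growth conditions, Developable surfaces.

\emph{Mathematics Subject Classification (2020)}: Primary: 35B65, 49N60; Secondary: 35J62, 35J70, 53A05.

\section{Introduction}

This paper concerns the weak solutions of the equation
\begin{equation}\label{equation}
\sum_{i=1}^{n}\frac{\partial}{\partial x_i}a^i(x,u,Du)=b(x,u,Du),\qquad x\in\Omega\subset\R^n,
\end{equation}
and, first of all, the local minimizers of the energy integral
\begin{equation}\label{integral}
\int_\Omega F(Du)\,dx ,
\end{equation}
where $F$ is convex. We ask how much ellipticity is needed for the continuity of $Du$. For \eqref{integral} and $n=2$ the answer is that strict convexity, which is necessary, is also sufficient.

In the uniformly elliptic case the continuity of the gradient is the core of Hilbert's 19th problem. It was proved by Morrey \cite{Morrey} in the plane, and by De Giorgi \cite{DeGiorgi} and Nash \cite{Nash} in every dimension. The theory of $p,q$-\emph{growth conditions}, founded by Marcellini \cite{M89,M91}, allows
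\begin{equation}\label{pq}
m(1+|\xi|^2)^{\frac{p-2}{2}}|\lambda|^2\le \sum_{i,j}\frac{\partial a^i}{\partial \xi_j}\lambda_i\lambda_j,
\qquad \Big|\frac{\partial a^i}{\partial \xi_j}\Big|\le M(1+|\xi|^2)^{\frac{q-2}{2}},
\end{equation}
and gives the local boundedness of $Du$ when $q/p$ is not too large. Cupini-Marcellini-Mascolo \cite{CMM}, whose article is our starting point, treat the full equation \eqref{equation} for $q/p<1+1/n$. For \eqref{integral} see Bella-Sch\"affner \cite{BS} and, in the plane, Bildhauer-Fuchs \cite{BF} ($q<2p$) and Sch\"affner \cite{Sch} ($q<3p$). For H\"older coefficients see De Filippis-Mingione \cite{DFM}, and for more general growth Eleuteri-Perrotta-Treu \cite{EPT}.

Under \eqref{pq} the equation is uniformly elliptic on bounded sets of gradients, so the step from Lipschitz to $C^1$ is classical. This step becomes the main difficulty when ellipticity may also be lost at \emph{finite} values of $\xi$. De Silva-Savin \cite{DS}, motivated by random surfaces, raised the basic question:
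\begin{center}
\emph{if $F$ is strictly convex, is every Lipschitz minimizer of \eqref{integral} of class $C^1$?}
\end{center}
Mooney \cite{Mooney20} showed that the answer is negative for $n=4$; see also his survey \cite{Mooney22}.

For $n=2$ the positive results known to us restrict either the degeneracy or the form of $F$. Let $\mathcal D$ be the set near which $D^2F$ has no positive lower bound, and $\mathcal S$ the set near which it has no upper bound. Minimizers are $C^1$ if $\mathcal D$ is finite or $\mathcal D\cap\mathcal S$ is empty \cite{DS}, and more generally, by Lacombe-Lamy \cite{LL}, if $\mathcal D\cap\mathcal S$ is finite. Orthotropic integrals were treated by Bousquet-Brasco \cite{BB} and Lindqvist-Ricciotti \cite{LR}. For integrands with a flat part see Santambrogio-Vespri \cite{SV} and Colombo-Figalli \cite{CF}. For general strictly monotone fields, Lamy-Tione \cite{LT} proved that the points of nondifferentiability form an $\mathcal H^1$-null set, and obtained partial $C^1$ regularity when the degeneracy is confined to curves.

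We remove every restriction. Theorem \ref{thm1} applies, for instance, to $F(\xi)=g(\xi_1)+g(\xi_2)$ with $g'$ a strictly increasing singular function, for which $\mathcal D=\mathcal S=\R^2$. It also applies to integrands which are not differentiable. Theorem \ref{thm2} deals with explicit $x,u$-dependence. As in \cite{CMM}, we also consider vector fields which are not gradients. For them an example in \cite{LL} shows that Lipschitz solutions need not be $C^1$, and Theorem \ref{thm3} states that the singular set is at most countable.

We now describe the method. A smooth solution $u$ and its conjugate function $\psi$ are saddle functions with locally bounded total curvature. Hence their curvature is small on all sufficiently small annuli around a given point. In Section \ref{s:link} we show that a function with small total curvature satisfies the mean value inequality along \emph{arbitrary} connected sets. In Section \ref{s:flat} we deduce that the sets on which $Du$ is almost constant are almost straight. Strict monotonicity keeps these sets apart, so the blow-ups converge in $C^1$, away from the origin, to a cone. Finally, in Section \ref{s:cones}, a one-dimensional argument shows that this cone is a plane. Only this last step needs the variational structure.

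That a single $C^2$ or $C^1$ surface with null spherical image is ruled is classical; see Hartman-Nirenberg \cite{HN}, Pogorelov \cite{Pog} and Korobkov \cite{Kor}. We need a version for sequences, whose $C^1$ compactness is precisely what has to be proved. The use of the pair $(u,\psi)$, and of strict monotonicity as absence of rank-one connections, comes from the theory of planar differential inclusions; see \v Sver\'ak \cite{Sv}, Kirchheim-Sz\'ekelyhidi \cite{KS} and \cite{LL,LT}.

\section{Main results}

\subsection{Assumptions}

From now on $\Omega$ is an open subset of $\R^2$. On the integrand in \eqref{integral} we assume that
\begin{equation}\label{convex}
F:\R^2\to\R\quad\text{is strictly convex.}
\end{equation}
A function $u\in W^{1,1}_\loc(\Omega)$ is a \emph{local minimizer} if $F(Du)\in L^1_\loc(\Omega)$ and $\int_\Omega\{F(Du+D\varphi)-F(Du)\}\,dx\ge0$ for all $\varphi\in W^{1,1}(\Omega)$ with compact support. When $u$ is not known to be locally Lipschitz, we also require
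\begin{equation}\label{growth}
m|\xi|^p-M\le F(\xi)\le M(1+|\xi|^q)
\end{equation}
for some $m,M>0$ and $1<p\le q<\infty$. No bound on $q/p$ is imposed.

For equation \eqref{equation} we assume that $b$ is a Carath\'eodory function and that $a=(a^1,a^2)$ is continuous and is a gradient with respect to $\xi$:
\begin{equation}\label{gradient}
a(x,u,\xi)=D_\xi F(x,u,\xi).
\end{equation}
Moreover, for every $\Omega'\Subset\Omega$ and $L>0$ there are $m,M>0$, $p\ge2$, $\alpha\in(0,1]$, $s>2$ and $b_0\in L^s(\Omega')$ such that, for $x,x'\in\Omega'$ and $|u|,|u'|,|\xi|,|\xi'|\le L$,
\begin{gather}
\big(a(x,u,\xi)-a(x,u,\xi')\big)\cdot(\xi-\xi')\ge m|\xi-\xi'|^p,\label{monotone}\\
|a(x,u,\xi)-a(x',u',\xi)|\le M(|x-x'|+|u-u'|)^\alpha,\qquad |b(x,u,\xi)|\le b_0(x).\label{holder}
\end{gather}
No differentiability of $a$ is assumed.

\subsection{Statement of the regularity result for minimizers}

\begin{theorem}\label{thm1}
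Let $F$ satisfy \eqref{convex} and let $u$ be a local minimizer of \eqref{integral} in $\Omega\subset\R^2$. If $u$ is locally Lipschitz continuous, or if \eqref{growth} holds, then $u\in C^1(\Omega)$.

Moreover, if $\Omega=B_1$ and $|Du|\le L$, then $Du$ has in $B_{1/2}$ a modulus of continuity which depends only on $F$ and $L$.
\end{theorem}

Assumption \eqref{convex} cannot be weakened. If a convex $F$ is affine on a segment $[\xi,\xi']$, then a piecewise affine function with gradients $\xi$ and $\xi'$ is a local minimizer. The modulus of continuity is obtained by compactness, and we do not give a rate.

\begin{corollary}\label{cor}
(i) Under \eqref{convex}, every local minimizer in $\R^2$ with bounded gradient is affine.

(ii) Let $F\in C^1(\R^2)$ be convex, not necessarily strictly. Then $DF(Du)$ has a continuous representative for every locally Lipschitz local minimizer $u$.
\end{corollary}

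\subsection{Statement of the regularity result with $x,u$-dependence}

\begin{theorem}\label{thm2}
Under \eqref{gradient}--\eqref{holder}, every weak solution $u\in W^{1,\infty}_\loc(\Omega)$ of \eqref{equation} in $\Omega\subset\R^2$ is of class $C^1(\Omega)$.
\end{theorem}

\subsection{The case without variational structure}

By the oscillation of a vector field on a set we mean the diameter of its essential range there.

\begin{theorem}\label{thm3}
Let $a:\R^2\to\R^2$ be continuous, with $(a(\xi)-a(\xi'))\cdot(\xi-\xi')>0$ for $\xi\ne\xi'$. Let $u\in W^{1,\infty}_\loc(\Omega)$ be a weak solution of $\dv a(Du)=0$. Then for every $\delta>0$ the set
\[
\Big\{x\in\Omega:\ \lim_{r\to0}\osc_{B_r(x)}Du>\delta\Big\}
\]
has no accumulation point in $\Omega$. In particular $Du$ is continuous at all points of $\Omega$ outside a countable set.
\end{theorem}

\section{A lemma linking curvature and increments}\label{s:link}

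We write $\xi^\perp=(-\xi_2,\xi_1)$. A vector field $a\in C^\infty(\R^2;\R^2)$ is called \emph{regular} if $Da(\xi)\lambda\cdot\lambda>0$ for all $\xi$ and all $\lambda\neq0$. Let $u$ be a smooth solution of $\dv a(Du)=0$ in a disc, with $a$ regular. Its \emph{stress} $\sigma$ and its \emph{conjugate function} $\psi$ are defined by
\[
\sigma=a(Du),\qquad D\psi=\sigma^\perp .
\]
Since $\mathrm{tr}\,(Da(Du)D^2u)=0$ and $\det Da>0$, we have
\begin{equation}\label{saddle}
\det D^2u<0\ \text{ wherever } D^2u\ne0,\qquad \det D^2\psi=\det Da(Du)\,\det D^2u\le0 .
\end{equation}
Hence $u$ and $\psi$ satisfy the maximum and minimum principles: for instance, at an interior maximum of $\psi+\varepsilon|x|^2$ we would have $\det D^2\psi>0$. So does every directional derivative $\partial_eu$, which solves $\dv(Da(Du)D\partial_eu)=0$.

We introduce the \emph{curvature measure}
\[
\mu_u=\big(|\det D^2u|+|\det D^2\psi|\big)\,dx .
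\]
It is preserved by the rescaling $u\mapsto u(x_0+r\,\cdot)/r$, in the sense that corresponding sets have equal measure. The identity
\[
2\det D^2w=2\partial_{12}(\partial_1w\,\partial_2w)-\partial_{22}\big((\partial_1w)^2\big)-\partial_{11}\big((\partial_2w)^2\big)
\]
and \eqref{saddle} give, for every smooth $\eta\ge0$ with compact support,
\begin{equation}\label{finite}
\int\eta\,d\mu_u\le\frac12\int|D^2\eta|\,\big(|Du|^2+|\sigma|^2\big)\,dx .
\end{equation}

Let $B$ be a closed disc. A \emph{cross-cut} is a simple arc which has distinct endpoints on $\partial B$ and otherwise lies in the interior of $B$. It divides $B$ into two \emph{sides}. Let $w$ be smooth near $B$. We call $t$ a \emph{good level} of $\partial_1w$ if it is a regular value both of $\partial_1w$ and of its restriction to $\partial B$. By Sard's theorem almost every level is good. For such $t$ the set $Z_t=\{\partial_1w=t\}\cap B$ is a finite disjoint union of smooth closed curves and of smooth cross-cuts transversal to $\partial B$. If $V(t)$ denotes the total variation of $\partial_2w$ along $Z_t$, the coarea formula gives
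\begin{equation}\label{coarea}
\int_\R V(t)\,dt=\int_B|\det D^2w|\,dx .
\end{equation}

\begin{lemma}\label{link}
Let $w$ be smooth near a closed disc $B$ of diameter $d$, and let $K=\int_B|\det D^2w|\,dx$. If $x,y$ belong to a connected set $\Gamma\subset B$, then
\begin{equation}\label{mv}
w(y)-w(x)\le\sup_{\Gamma}\,Dw\cdot(y-x)+2d\sqrt K .
\end{equation}
\end{lemma}

\begin{proof}
After a rotation $y-x=|y-x|e_1$. Let $t_0=\sup_\Gamma\partial_1w$ and $\kappa>\sqrt K$. By \eqref{coarea} there is a good level $t\in(t_0,t_0+\kappa)$ with $V(t)\le\kappa$. The points $x,y$ lie in the same component $G$ of $B\setminus Z_t$, and $\partial_1w<t$ in $G$.

We move along the segment from $x$ to $y$. If we leave $G$, we do so at a point $P$ of one of the curves $\gamma$ which form $Z_t$. Let $P'$ be the last point of the segment on $\gamma$. After $P'$ the segment lies on the side of $\gamma$ which contains $y$, and hence $G$. All points of that side close to $\gamma$ belong to $G$, so just after $P'$ we are in $G$ again. We repeat the procedure. Each curve occurs at most once.

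Since $P_2=P'_2$, integration along $\gamma$ from $P$ to $P'$ gives
\[
w(P')-w(P)=t|P'-P|+\int\partial_2w\,dx_2=t|P'-P|-\int(x_2-P_2)\,d(\partial_2w).
\]
On the rest of the segment $\partial_1w\le t$. Adding up, we obtain
\[
w(y)-w(x)\le t|y-x|+d\,V(t)\le t_0|y-x|+2d\kappa ,
\]
and we let $\kappa\to\sqrt K$.
\end{proof}

\section{Local Lipschitz continuity and approximation}

\subsection{An a-priori gradient bound}

We need a gradient bound which is independent of the ellipticity. Its proof applies Minty's parametrization of monotone graphs \cite{Minty} to the inverse of the Jacobian matrix of $(u,\psi)$.

\begin{lemma}\label{pointwise}
Let $a$ be regular with $a(0)=0$, and let $u$ be a smooth solution near a closed disc $B$. Then at every $x\in B$
\[
\dist(x,\partial B)\,\sigma\cdot Du\le2\,|Du+\sigma|\,\Theta,\qquad\text{where }\ \Theta=\osc_Bu+\osc_B\psi .
\]
\end{lemma}

\begin{proof}
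For $\xi\ne0$ let $X=\xi/(a(\xi)\cdot\xi)$, $Y=a(\xi)/(a(\xi)\cdot\xi)$ and $H=X+Y$. Since $X\cdot Y>0$, we have $|H|\ge|X|$ and $|H|\ge|Y|\ge1/|\xi|$. Expanding the product, we find
\[
\big(X(\xi)-X(\xi')\big)\cdot\big(Y(\xi)-Y(\xi')\big)=\frac{(\xi-\xi')\cdot(a(\xi)-a(\xi'))}{(a(\xi)\cdot\xi)\,(a(\xi')\cdot\xi')} .
\]
Hence $DX\lambda\cdot DY\lambda>0$ for $\lambda\ne0$. Therefore $DH$ is invertible and $|DX\lambda|,|DY\lambda|\le|DH\lambda|$.

Put $G=H(Du)$ where $Du\neq0$. We must prove that $\dist(x,\partial B)\le2|G(x)|\Theta$ at such points. By \eqref{saddle}, $G$ is a local diffeomorphism on the set $U$ of interior points at which $Du\ne0$ and $D^2u\ne0$. By Sard's theorem, for almost every $x\in U$ the direction of $G(x)$ is a regular value of $G/|G|$. Fix such an $x$.

On the set of $y\in B$ with $G(y)\in(0,1]\,G(x)$ we have $D^2u\ne0$, so $DG$ is invertible there. This set is compact, because on it $|Du|\ge1/|G(x)|$ and $|G|\ge1/\max_B|Du|$. Consequently the curve $y(t)$ defined by $y(0)=x$ and $G(y(t))=(1-t)G(x)$ reaches $\partial B$ at some time $T<1$. Along it
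\[
y'=Y\,(u\circ y)'+X^\perp(\psi\circ y)',
\]
by the identity $(\xi\cdot\lambda)\sigma+(\sigma^\perp\cdot\lambda)\xi^\perp=(\sigma\cdot\xi)\lambda$. The variations of $X$ and $Y$ along the curve are at most $T|G(x)|$, and their final values have modulus at most $(1-T)|G(x)|$. An integration by parts gives $\dist(x,\partial B)\le|G(x)|\Theta$. By continuity this holds at all points of $\overline U$ where $Du\ne0$.

Finally let $x\notin\overline U$ with $Du(x)\ne0$. Then $Du$ is constant on the disc with center $x$ and radius $\varrho=\dist(x,\overline U\cup\partial B)$, so $\varrho\le\osc_Bu/|Du(x)|\le|G(x)|\Theta$. We conclude by using the previous inequality at a nearest point of $\overline U\cup\partial B$.
\end{proof}

\begin{proposition}\label{lip}
In the setting of Lemma \ref{pointwise} assume that, for some $M>0$ and $\theta\in(0,1)$,
\begin{equation}\label{theta}
|\xi|+|a(\xi)|\le M\big(1+a(\xi)\cdot\xi\big)^\theta\quad\text{for all }\xi,\qquad \int_B|Du|\,dx\le M .
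\end{equation}
Then on each smaller concentric disc $|Du|$ is bounded by a constant depending only on $M$, $\theta$ and the two radii.
\end{proposition}

\begin{proof}
We shrink the disc at each step. By Fubini's theorem the oscillation of $u$ is bounded on some circle close to $\partial B$, and therefore inside it. We test the equation with $\eta^N(u-c)$, where $\eta$ is a cut-off function, $N=1/(1-\theta)$ and $c$ is the value of $u$ at the center. This gives
\[
\int\eta^N\sigma\cdot Du\,dx\le C\int\big(\eta^N(1+\sigma\cdot Du)\big)^\theta dx .
\]
By Young's inequality $\sigma\cdot Du$, and hence $|D\psi|=|\sigma|$, is locally bounded in $L^1$. The oscillation of $\psi$ is then bounded in the same way as that of $u$. Now Lemma \ref{pointwise} gives $\sigma\cdot Du\le C(1+\sigma\cdot Du)^\theta$ pointwise, and \eqref{theta} concludes the proof.
\end{proof}

\subsection{The approximating sequences}

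We denote by $\A$ either the subdifferential of a strictly convex function on $\R^2$, or a continuous strictly monotone vector field. In both cases each $\A(\xi)$ is compact and convex, and
\begin{equation}\label{strict}
(\sigma-\sigma')\cdot(\xi-\xi')>0\qquad\text{if }\ \xi\ne\xi',\ \sigma\in\A(\xi),\ \sigma'\in\A(\xi').
\end{equation}

\begin{definition}
A sequence of smooth solutions $u_k$ of $\dv a_k(Du_k)=0$, with $a_k$ regular, is \emph{admissible for $\A$} if:

(i) the gradients $Du_k$ are uniformly bounded, and the fields $a_k$ are locally uniformly bounded;

(ii) whenever $\xi_k\to\xi$ and $a_k(\xi_k)\to\sigma$ along a subsequence, $\sigma\in\A(\xi)$.
\end{definition}

\begin{proposition}\label{approx}
Let $u$ be as in Theorem \ref{thm1} or in Theorem \ref{thm3}. In every disc $B'\Subset\Omega$, $u$ is the uniform limit of a sequence which is admissible for some $\A$. In the case of Theorem \ref{thm1}, $\A$ is a subdifferential. If moreover $|Du|\le L$ in $\Omega$, then $\A$, the fields $a_k$ and the bound on $Du_k$ depend only on $F,L,B',\Omega$.
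\end{proposition}

\begin{proof}
Let $B\Subset\Omega$ be a larger concentric disc, and let $\rho_\varepsilon$ be radial mollifiers.

\emph{Step 1. Reduction to polynomial growth.} Suppose that $|Du|\le L$ near $\overline B$. In the case of Theorem \ref{thm1}, let $F_1$ be a convex Lipschitz extension of the restriction of $F$ to $\{|\xi|\le L+1\}$. The function $F_1+(|\xi|-L-1)_+^2$ is strictly convex and satisfies \eqref{growth} with $p=q=2$. For this integrand $u$ is minimal under small Lipschitz variations and hence, by convexity and density, under all variations. So we may assume \eqref{growth}.

In the case of Theorem \ref{thm3} we replace $a$ by $\chi a+C(|\xi|-L)_+\,\xi/|\xi|$. Here $0\le\chi\le1$ is smooth, has compact support and equals $1$ for $|\xi|\le L+2$. We have
\[
\big((\chi a)(\xi)-(\chi a)(\xi')\big)\cdot(\xi-\xi')\ge-C_1|\xi-\xi'|^2\qquad\text{for }|\xi-\xi'|\le1 ,
\]
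while the second addendum is monotone, with derivative at least $C/(L+1)$ for $|\xi|>L+1$. For large $C$ the new field is locally, and thus globally, strictly monotone. It differs from $C\xi$ by a bounded field, and $u$ is still a solution.

\emph{Step 2. Minimizers.} Let $F_k=F*\rho_{1/k}+|\xi|^2/(2k)\ge F$ and $a_k=DF_k$. Let $g_k=u*\rho_{\varepsilon_k}$, where $\varepsilon_k\to0$ so slowly that $\int_B(F_k-F)(Dg_k)\,dx\to0$. Smooth data on a circle satisfy the bounded slope condition. By Hartman-Stampacchia \cite{HS}, the problem $\dv a_k(Du_k)=0$ in $B$, $u_k=g_k$ on $\partial B$ therefore has a Lipschitz solution, which is smooth in the interior by the classical theory. By minimality and Jensen's inequality
\[
\limsup_k\int_BF(Du_k)\,dx\le\limsup_k\int_BF_k(Dg_k)\,dx\le\int_BF(Du)\,dx .
\]
By lower semicontinuity and strict convexity, $u_k\rightharpoonup u$ in $W^{1,p}(B)$.

We may assume $q\ge2$. The functions $F_k-F_k(0)-DF_k(0)\cdot\xi$ satisfy \eqref{growth} with uniform constants. By Fenchel's identity their gradients $\hat a_k=a_k-a_k(0)$ satisfy $\hat a_k\cdot\xi\ge c|\xi|^p+c|\hat a_k|^{q/(q-1)}-C$. Thus \eqref{theta} holds uniformly, and Proposition \ref{lip} bounds $Du_k$ in $B'$. After discarding finitely many $k$, the bound has the stated dependence.

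\emph{Step 3. Equations.} Let $a_k=a*\rho_{1/k}+\xi/k$ and $g_k=u*\rho_{1/k}$, and define $u_k$ by the same Dirichlet problem. Testing with $u_k-g_k$ we bound $Du_k$ in $L^2(B)$. Proposition \ref{lip}, with $\theta=1/2$, then bounds $Du_k$ locally in $L^\infty$. By the equations for $u_k$ and $u$,
\begin{multline*}
\int_B\big(a_k(Du_k)-a_k(Dg_k)\big)\cdot D(u_k-g_k)\,dx\\
=\int_B\big(a(Du)-a_k(Dg_k)\big)\cdot D(u_k-g_k)\,dx\to0 .
\end{multline*}
Since $a_k\to a$ locally uniformly and $a$ is strictly monotone, $D(u_k-g_k)\to0$ in measure. Hence $u_k\to u$.
\end{proof}

\section{Solutions with vanishing curvature}\label{s:flat}

\subsection{Assumptions and rulings}\label{ss:hyp}

Let $B$ be a closed disc. Let $(v_j)$ be admissible for $\A$ near $B$, with conjugate functions $\psi_j$. Until the end of Section \ref{ss:compact} we assume that
\begin{equation}\label{H}
v_j\to v\ \text{ and }\ \psi_j\to\psi\ \text{ uniformly in }B,\qquad K_j:=\mu_{v_j}(B)\to0 .
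\end{equation}
A compact set $S\subset B$ is called a \emph{ruling with slope $z$} if, along a subsequence, it is the Hausdorff limit of compact connected sets $\gamma_j\subset B$ such that $\sup_{\gamma_j}|Dv_j-z|\to0$.

\begin{lemma}\label{disjoint}
If $x,y$ belong to a ruling with slope $z$, then there is $\sigma\in\A(z)$ such that
\begin{equation}\label{affine}
v(y)-v(x)=z\cdot(y-x),\qquad \psi(y)-\psi(x)=\sigma^\perp\cdot(y-x).
\end{equation}
Two rulings with different slopes have at most one point in common.
\end{lemma}

\begin{proof}
We apply Lemma \ref{link} to $\pm v_j$ and $\pm\psi_j$ with $\Gamma=\gamma_j$. In the limit we obtain the first identity, and we find that $\psi(y)-\psi(x)$ lies between the minimum and the maximum of $\sigma^\perp\cdot(y-x)$ over $\sigma\in\A(z)$. Since $\A(z)$ is convex, the second identity follows.

If $x\ne y$ also belong to a ruling with slope $z'$, then $z-z'$ is orthogonal to $y-x$ and $\sigma-\sigma'$ is parallel to it. By \eqref{strict}, $z=z'$.
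\end{proof}

\subsection{The straightening lemma}

\begin{lemma}\label{straight}
Let $P_j,P_j'$ be interior points of $B$, let $|e|=1$, and assume that
\[
\partial_ev_j(P_j)<t'<t''<\partial_ev_j(P_j')\qquad\text{for all large }j .
\]
Then, along a subsequence, there are cross-cuts $\gamma_j$ separating $P_j$ from $P_j'$ and a vector $z$ with $t'\le z\cdot e\le t''$ such that $\sup_{\gamma_j}|Dv_j-z|\to0$ and $\gamma_j$ converges in the Hausdorff distance to a line segment, possibly reduced to a point.
\end{lemma}

\begin{proof}
We may take $e=e_1$. Fix a large $j$ and put $\tau=K_j^{1/4}+1/j$. The constants below depend only on $B$ and $t''-t'$.

\emph{Step 1. A grid of levels.} For $c\in[0,\tau)^2$ let
\[
Z=\{x\in B:\ \partial_1v_j\in c_1+\tau\mathbb Z\ \text{ or }\ \partial_2v_j\in c_2+\tau\mathbb Z\}.
\]
For almost every $c$ all these levels are good and $P_j,P_j'\notin Z$. By \eqref{coarea}, the variation of $Dv_j$ along $Z$ has mean value at most $2K_j/\tau\le2\tau^3$ with respect to $c$. The set $Dv_j(B)$ has area at most $K_j$, so it meets the lattice $c+\tau\mathbb Z^2$ for at most a fraction $\tau^2$ of the values of $c$.

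We can thus choose $c$ so that $Z$ is a finite union of \emph{pairwise disjoint} curves, on each of which $\osc Dv_j\le\tau^2$. By the maximum principle for $\partial_1v_j$ and $\partial_2v_j$, none of these curves is closed. On the closure of each component of $B\setminus Z$, the gradient $Dv_j$ stays in a square of side $\tau$.

Let $\gamma^1,\dots,\gamma^N$ be the cross-cuts of $Z$ which separate $P_j$ from $P_j'$. Let $E^i$ be the closure of the side of $\gamma^i$ containing $P_j'$. We order the cross-cuts so that $E^i$ decreases. Two consecutive terms of the list $P_j,\gamma^1,\dots,\gamma^N,P_j'$ lie in the closure of one component of $B\setminus Z$. We pick $x^i\in\gamma^i$ and put $z^i=Dv_j(x^i)$. There is then a run of consecutive indices along which $z^i_1\in[t',t'']$, which starts with $z^i_1\le t'+\tau$ and ends with $z^i_1\ge t''-\tau$.

\emph{Step 2. Two close cross-cuts.} Let $i_0$ be the first index of the run. As long as it is possible, let $i_{l+1}$ be the first index $i>i_l$ of the run with $|z^i-z^{i_l}|\ge\tau$. The closures of the intermediate components form a connected set which contains $\gamma^{i_l}$ and $\gamma^{i_{l+1}}$, and on which
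\begin{equation}\label{block}
|Dv_j-z^{i_l}|\le(1+\sqrt2)\tau\le3\tau .
\end{equation}
In particular the number of steps is at least $(t''-t')/(3\tau)-1$.

The functions $d_l=\dist(\cdot,E^{i_l})$ are $1$-Lipschitz, uniformly bounded on $B$ and nondecreasing in $l$. Hence for some $l$ we have $\int_B(d_{l+1}-d_l)\,dx\le C\tau$, and therefore $d_{l+1}-d_l\le C\tau^{1/3}$ in $B$. Put $\gamma=\gamma^{i_l}$ and $\gamma'=\gamma^{i_{l+1}}$. For $x\in\gamma$ we have $d_l(x)=0$ and $x\notin E^{i_{l+1}}$. So a point $y$ of $E^{i_{l+1}}$ nearest to $x$ lies on $\gamma'$, and
\begin{equation}\label{close}
|x-y|\le C\tau^{1/3}.
\end{equation}

\emph{Step 3. Straightness.} Let $\ell,\ell'$ be the affine functions tangent to $v_j$ at $x^{i_l}$ and $x^{i_{l+1}}$. We apply Lemma \ref{link} to $\pm v_j$ three times: on $\gamma$, on $\gamma'$, and on the connected set where \eqref{block} holds. Since $\sqrt{K_j}\le\tau^2$, for $x,y$ as in \eqref{close} we get
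\begin{gather*}
|(v_j-\ell)(x)|\le C\tau^2,\qquad|(v_j-\ell')(y)|\le C\tau^2,\\
|(v_j-\ell)(y)-(v_j-\ell)(x)|\le3\tau|x-y|+C\tau^2 .
\end{gather*}
Hence $|(\ell'-\ell)(y)|\le C\tau^{4/3}$. As $|D\ell'-D\ell|\ge\tau$, the point $y$ is within $C\tau^{1/3}$ of the line $\{\ell=\ell'\}$. By \eqref{close} the same is true for every $x\in\gamma$. We set $\gamma_j=\gamma$ and pass to a subsequence. The limit is a compact connected subset of a line.
\end{proof}

\begin{remark}\label{folded}
Let $S$ be the limit segment. We may assume that the endpoints of $\gamma_j$ converge. If their limits are distinct, then $S$ is a chord of $B$. If they coincide, we call the sequence \emph{folded}. In that case one side of $\gamma_j$ is bounded by $\gamma_j$ and by an arc of $\partial B$ of vanishing length. This \emph{thin side} lies in the convex hull of its boundary, so its closure converges to $S$ as well. It contains $P_j$ or $P_j'$.
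\end{remark}

\subsection{Compactness of the gradients}\label{ss:compact}

\begin{proposition}\label{compact}
Under \eqref{H}, $v$ is of class $C^1$ and $Dv_j\to Dv$ locally uniformly in the interior of $B$.
\end{proposition}

\begin{proof}
It suffices to prove that the $Dv_j$ are locally equicontinuous. Otherwise, along a subsequence, there are points $P_j,P_j'$ converging to the same interior point $x_0$, a unit vector $e$ and numbers $t'<t''$ as in Lemma \ref{straight}. We apply the lemma successively to four disjoint closed subintervals of $[t',t'']$.

We obtain cross-cuts $\gamma_j^1,\dots,\gamma_j^4$ converging to segments $S^1,\dots,S^4$, which are rulings with four different slopes. In particular the cross-cuts are pairwise disjoint for large $j$. Each of them meets $[P_j,P_j']$, so each $S^i$ contains $x_0$ and reaches $\partial B$. By Lemma \ref{disjoint}
\begin{equation}\label{only}
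S^i\cap S^{i'}=\{x_0\}\qquad\text{for }i\ne i' .
\end{equation}

Two distinct chords through $x_0$ have interlacing endpoints, while disjoint cross-cuts do not. So at least three of the four sequences are folded. Each thin side contains $P_j$ or $P_j'$. Hence, for some $i\ne i'$, the thin sides of $\gamma^i_j$ and $\gamma^{i'}_j$ intersect for infinitely many $j$. Two intersecting sides of disjoint cross-cuts either cover $B$ or are nested, and thin sides cannot cover $B$. Therefore $S^i\subset S^{i'}$ or $S^{i'}\subset S^i$, which contradicts \eqref{only}.
\end{proof}

\begin{proposition}\label{chord}
Assume \eqref{H} and that $Dv_j\to Dv$ uniformly in $B$. Let $x_0$ be an interior point such that $Dv$ is not constant in any neighborhood of $x_0$. Then $Dv$ is constant on some chord of $B$ through $x_0$.
\end{proposition}

\begin{proof}
Take $P'$ close to $x_0$ with $Dv(P')\ne Dv(x_0)$. Lemma \ref{straight}, with $P_j=x_0$ and $P_j'=P'$, gives a segment $S$ meeting $[x_0,P']$ on which $Dv$ equals a constant different from $Dv(x_0)$ and $Dv(P')$. Thus $x_0,P'\notin S$. By Remark \ref{folded} the sequence is not folded, so $S$ is a chord. Now let $P'\to x_0$.
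\end{proof}

\subsection{The blow-up limits are cones}

\begin{proposition}\label{cone}
Let $(v_j)$ be admissible for $\A$, with $v_j$ defined in the disc $B_j(0)$ and $v_j(0)=\psi_j(0)=0$. Assume that $\mu_{v_j}(E)\to0$ for every compact set $E\subset\R^2\setminus\{0\}$. Then a subsequence converges in $C^1_\loc(\R^2\setminus\{0\})$ to a positively $1$-homogeneous function $v$. Moreover there is $\sigma\in L^\infty(\R^2;\R^2)$ such that
\begin{equation}\label{limit}
\dv\sigma=0\ \text{ in }\R^2,\qquad\sigma\in\A(Dv)\ \text{ a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Along a subsequence $v_j\to v$ and $\psi_j\to\psi$ locally uniformly, with $v,\psi$ Lipschitz in $\R^2$. By Proposition \ref{compact}, $Dv_j\to Dv$ locally uniformly away from $0$. Given $x\ne0$ and $\varepsilon>0$, there is a disc around $x$ in which, for large $j$, the stresses stay within distance $\varepsilon$ of the convex set $\A(Dv(x))$. So their weak$^*$ limit $\sigma$ satisfies \eqref{limit}.

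Let $\Sigma$ be the set of points $x\neq0$ near which $Dv$ is not constant, and let $x_0\in\Sigma$. Outside $\Sigma$ the gradient takes countably many values, while in every disc around $x_0$ it takes uncountably many. So there are points $x_i\in\Sigma$ with $x_i\to x_0$ and $Dv(x_i)\ne Dv(x_0)$.

Let $B$ be a closed disc which avoids $0$ and has $x_0$ in its interior. By Proposition \ref{chord} there are chords through $x_0$ and through $x_i$ on which $Dv$ is constant. The latter cannot meet the former, so they converge to it. This shows that the chord through $x_0$ is unique. By restricting to a small disc we see that the line $\Lambda(x_0)$ containing it does not depend on $B$. We have also shown that $\Lambda(x_i)\to\Lambda(x_0)$. Every compact segment which avoids $0$ is interior to a closed disc which avoids $0$. Hence $Dv$ is constant on the component of $\Lambda(x_0)\setminus\{0\}$ containing $x_0$.

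Suppose that $0\notin\Lambda(x_0)$. Then $0\notin\Lambda(x_i)$ for large $i$, and $Dv$ takes two different constant values $z,z'$ on the entire lines $\Lambda(x_0),\Lambda(x_i)$. These lines are therefore parallel; let $e$ be their direction. The segments $[x_0,x_0+Te]$ and $[x_i,x_i+Te]$ are rulings in suitable discs. We write \eqref{affine} for both, subtract, divide by $T$ and let $T\to\infty$. Since $v$ and $\psi$ are Lipschitz, we find $\sigma\in\A(z)$ and $\sigma'\in\A(z')$ with
\[
(z-z')\cdot e=0,\qquad(\sigma-\sigma')^\perp\cdot e=0 .
\]
This contradicts \eqref{strict}.

Thus $Dv$ is constant on each open ray from the origin which meets $\Sigma$. On the other rays it is locally constant, hence constant. Since $v(0)=0$, the function $v$ is $1$-homogeneous.
\end{proof}

\section{Homogeneous solutions}\label{s:cones}

Here the variational structure enters. Convexity gives two inequalities for each pair of gradients, and monotonicity is only their sum. We use the two separately.

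\begin{proposition}\label{plane}
Let $F$ satisfy \eqref{convex}. Let $v\in C^1(\R^2\setminus\{0\})$ be positively $1$-homogeneous, and assume that \eqref{limit} holds with $\A=\partial F$ for some bounded $\sigma$. Then $v$ is linear.
\end{proposition}

\begin{proof}
Suppose that $v$ is not linear.

\emph{Step 1. Reduction to one variable.} We replace $\sigma$ by a weak$^*$ limit, as $T\to\infty$, of $T^{-1}\int_0^T\sigma(e^tx)\,dt$. This preserves \eqref{limit}, because $Dv$ is $0$-homogeneous and the sets $\partial F(\xi)$ are closed and convex. Now $\sigma$ is $0$-homogeneous, and $\sigma^\perp=D\psi$ with $\psi$ Lipschitz and $1$-homogeneous.

There is a segment, on a line which avoids the origin, along which $v$ differs from its affine interpolant. Replacing $v,\sigma,F(\xi)$ by $-v,-\sigma,F(-\xi)$ if necessary, we may assume that the difference has a negative minimum. Consider the last minimum point in the clockwise order. In a small sector which follows the ray through this point, $v$ is strictly larger than its tangent plane along the ray.

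We rotate this ray to the positive $x_2$-axis and subtract the tangent plane. We rotate and translate $F$ accordingly, and normalize $F(0)=0$. For $x_2>0$ and $s=x_1/x_2$ we write $v=x_2f(s)$ and $\psi=x_2h(s)$. Then $f\in C^1$, $h$ is locally Lipschitz and, for some $s_0>0$,
\[
f(0)=f'(0)=0,\qquad f>0\ \text{ in }(0,s_0].
\]
The gradient and the stress are
\[
z(s)=(f',\,f-sf'),\qquad\sigma(s)=(h-sh',\,-h')\in\partial F(z(s))\quad\text{for a.e. }s .
\]
Note that $z(s)\ne0$ in $(0,s_0]$ and that $\sigma\cdot z=f'h-fh'$.

\emph{Step 2. Two inequalities.} Let $R(s)=\int_0^sf'h'\,dt$ and $\Phi=F(z)-f'h+R$. For almost every $r$ and every $s$ in $[0,s_0]$ we have
\[
F(z(s))-F(z(r))\ge\sigma(r)\cdot(z(s)-z(r)),
\]
and a direct computation gives
\begin{align*}
\sigma(r)\cdot(z(s)-z(r))&=h(r)\big(f'(s)-f'(r)\big)+\int_r^sh'(r)\big(f'(s)-f'(t)\big)\,dt,\\
\big[f'h-R\big]_r^s&=h(r)\big(f'(s)-f'(r)\big)+\int_r^sh'(t)\big(f'(s)-f'(t)\big)\,dt .
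\end{align*}
Hence $\Phi(s)-\Phi(r)\ge-C|s-r|\,\omega(|s-r|)$, where $\omega$ is the modulus of continuity of $f'$. By continuity this holds for all $r,s$, in either order. So $\Phi'\equiv0$, that is,
\begin{equation}\label{energy}
F(z)=f'h-R\qquad\text{in }[0,s_0].
\end{equation}

Let $I$ be the closed interval between the essential lower and upper limits of $h'$ as $s\to0^+$. For $c\in I$ the vector $\sigma_c=(h(0),-c)$ belongs to $\partial F(0)$. Put
\[
h_c=h-h(0)-cs,\qquad R_c=R-cf=\int_0^sf'h_c'\,dt .
\]
By \eqref{energy}, $F(z)-\sigma_c\cdot z=f'h_c-R_c$ and $\sigma\cdot z-F(z)=R_c-fh_c'$. Both quantities are positive, by strict convexity. Thus
\begin{equation}\label{two}
fh_c'<R_c<f'h_c\qquad\text{in }(0,s_0],
\end{equation}
where the first inequality holds almost everywhere and the second everywhere. In particular $h_c/f$ is strictly decreasing. So $h_c$ is either negative or positive on some interval $(0,s_c)$.

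\emph{Step 3. For no $c\in I$ is $h_c$ negative near $0$.} Otherwise let $\lambda=R_c/h_c$ in $(0,s_c)$. By \eqref{two}, $\lambda>f'$, so $\lambda(s_1)>0$ for some $s_1<s_c$. Almost everywhere on the set where $\lambda>0$ we have $fh_c'<R_c<0$, and therefore
\[
h_c'<0,\qquad\lambda'=\frac{h_c'\,(f'h_c-R_c)}{h_c^2}<0 .
\]
Since $\lambda$ is locally Lipschitz, it follows that $\lambda\ge\lambda(s_1)$, and that $h_c'<0$ a.e., on the whole of $(0,s_1]$. But then $|R_c(s)|\le|h_c(s)|\max_{[0,s]}|f'|$. So $\lambda(s)\to0$ as $s\to0$, a contradiction.

\emph{Step 4. Conclusion.} Fix $c\in I$. By Step 3, $h_c>0$ in $(0,s_c)$. Let $\varrho=R_c/f$. By \eqref{two}, $\varrho>h_c'$ a.e., so $\varrho(s_1)>0$ for some $s_1<s_c$. Almost everywhere on the set where $\varrho>0$ we have $f'h_c>R_c>0$, and therefore
\[
f'>0,\qquad\varrho'=\frac{f'\,(fh_c'-R_c)}{f^2}<0 .
\]
Hence $\varrho$ is positive and decreasing, and $f'>0$, on the whole of $(0,s_1]$. Now
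\[
c+\varrho(s)=\int_0^sh'f'\,dt\Big/\int_0^sf'\,dt
\]
is a mean value of $h'$ with a positive weight. So its limit $c^*$ as $s\to0$ belongs to $I$. Since $h'<c+\varrho<c^*$ a.e. in $(0,s_1)$, the function $h_{c^*}$ is negative there. This contradicts Step 3.
\end{proof}

\section{Continuity of the gradient}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm3}}

For an admissible sequence $(u_k)$ in an open disc $U$, the measures $\mu_{u_k}$ are locally bounded by \eqref{finite}. We always pass to a subsequence along which they converge weakly$^*$ to a Radon measure $\mu$. We then set
\[
J(x)=\lim_{r\to0}\limsup_{k\to\infty}\,\osc_{B_r(x)}Du_k .
\]

\begin{proposition}\label{core}
For every $\delta>0$ the set $\{J>\delta\}$ is locally finite in $U$. If $\A$ is a subdifferential, then $J\equiv0$.
\end{proposition}

\begin{proof}
Suppose that $J(x_j)>\delta$ for a sequence of distinct points in a compact subset of $U$. Then $\mu(\{x_j\})\to0$, and we choose $r_j\to0$ with $\mu(\overline B_{r_j}(x_j))\to0$. Next we choose increasing indices $k_j$ such that
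\[
\mu_{u_{k_j}}(\overline B_{r_j}(x_j))\to0,\qquad\osc_{B_{r_j/j}(x_j)}Du_{k_j}>\delta .
\]
The functions
\begin{equation}\label{rescale}
v_j(x)=\frac{u_{k_j}(x_j+r_jx)-u_{k_j}(x_j)}{r_j}
\end{equation}
satisfy \eqref{H} in $\overline B_1$ along a subsequence, while $\osc_{B_{1/j}}Dv_j>\delta$. This contradicts Proposition \ref{compact}.

Now let $\A$ be a subdifferential and suppose that $J(x_0)>\delta>0$. Take $x_j=x_0$ and $r_j=j^{-2}$, and let $A_j=\{j^{-3}\le|x-x_0|\le j^{-1}\}$. Then $\mu(A_j)\le\mu(\overline B_{1/j}(x_0)\setminus\{x_0\})\to0$. We choose increasing indices $k_j$ such that
\[
\mu_{u_{k_j}}(A_j)\to0,\qquad\osc_{B_{r_j}(x_0)}Du_{k_j}>\delta .
\]
Propositions \ref{cone} and \ref{plane} apply to \eqref{rescale}. So, along a subsequence, $Dv_j$ converges uniformly on $\partial B_1$ to a constant. By the maximum principle for $\partial_1v_j$ and $\partial_2v_j$ the convergence is uniform in $B_1$. This contradicts $\osc_{B_1}Dv_j>\delta$.
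\end{proof}

We apply Proposition \ref{core} to the sequence given by Proposition \ref{approx}. Since $Du_k\to Du$ weakly$^*$, we have $\lim_{r\to0}\osc_{B_r(x)}Du\le J(x)$. This proves Theorem \ref{thm3} and the first part of Theorem \ref{thm1}. In the latter case it also shows that a subsequence of the approximations converges in $C^1_\loc$.

Suppose that the second part of Theorem \ref{thm1} fails. Then there are $\delta>0$, local minimizers $u^i$ in $B_1$ with $|Du^i|\le L$, and points $x_i,y_i\to x_0\in\overline B_{1/2}$ such that $|Du^i(x_i)-Du^i(y_i)|>\delta$. For each $i$ we choose an approximation $u^i_{k_i}$ in $B_{3/4}$, with $k_i>k_{i-1}$, which satisfies the same inequality. By the last assertion of Proposition \ref{approx} this diagonal sequence is admissible. It has $J(x_0)\ge\delta$, against Proposition \ref{core}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), apply the second part of Theorem \ref{thm1} to $u(Rx)/R$ and let $R\to\infty$.

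For (ii) we work in a disc where $|Du|\le L$. Adding $(|\xi|-L)_+^2$, we may assume that $F$ is superlinear. Its convex conjugate $F^*$ is then finite, and it is strictly convex because $F\in C^1$. The field $\sigma=DF(Du)$ is bounded and divergence free, so $\sigma=(Dw)^\perp$ for a Lipschitz function $w$. Since $Du\in\partial F^*(\sigma)$, for $\varphi$ with compact support we have
\[
\int\big\{F^*\big(\sigma+(D\varphi)^\perp\big)-F^*(\sigma)\big\}\,dx\ge\int Du\cdot(D\varphi)^\perp dx=0 .
\]
Thus $w$ is a local minimizer for the integrand $F^*(\xi^\perp)$, and $w\in C^1$ by Theorem \ref{thm1}.
\end{proof}

\subsection{Estimate of the $x,u$-dependence and of the right hand side $b$}

For equation \eqref{equation} the derivatives of $u$ no longer satisfy the maximum principle. We replace it by the following estimate, which we prove by a finite De Giorgi iteration. For a unit vector $e$ we write $\Delta_hu(x)=(u(x+he)-u(x))/h$.

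\begin{lemma}\label{almost}
Let $u$ be a weak solution of $\dv A(x,Du)=g$ in $B_4$ with $|Du|\le L$, where $L\ge1$. Assume that $\|g\|_{L^s(B_4)}\le M$ with $2<s<\infty$, and that for $|\xi|,|\xi'|\le L$
\begin{gather*}
|A(x,\xi)|\le M,\qquad|A(x,\xi)-A(x',\xi)|\le M|x-x'|^\alpha,\\
\big(A(x,\xi)-A(x,\xi')\big)\cdot(\xi-\xi')\ge m|\xi-\xi'|^p .
\end{gather*}
Then there are $\kappa,C,h_0>0$, depending only on $m,M,L,p,\alpha,s$, such that for $0<h\le h_0$
\[
\operatorname*{ess\,sup}_{B_1}\partial_eu\le\sup_{B_2}\Delta_hu+Ch^\kappa .
\]
\end{lemma}

\begin{proof}
It suffices to prove that, for $1\le R\le2$ and small $h$,
\begin{equation}\label{step}
\sup_{B_{R-Ch^\kappa}}\Delta_hu\le\sup_{B_R}\Delta_{2h}u+Ch^\kappa .
\end{equation}
Indeed we can then use \eqref{step} with the steps $h/2,h/4,\dots$ and sum the errors.

Fix $\beta\in(2,s)$ and $\kappa>0$ such that
\[
(p+3)\kappa\le\min\{\alpha,1-\beta/s\},\qquad2+2\kappa<\beta .
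\]
Let $w=\Delta_hu$, $\delta=h^\kappa\ge h$ and $t_0=\sup_{B_R}\Delta_{2h}u$. For $t\ge t_0$ and $1/2\le r\le R$ let $E(t,r)=|\{w>t\}\cap B_r|$. Take a cut-off function $\eta$ between $B_{r-\delta}$ and $B_r$, with $|D\eta|\le2/\delta$.

We subtract the equations at $x+he$ and at $x$, and test with $h\eta(w-t)_+$. Since $hDw=Du(\cdot+he)-Du$ and $(w-t)_+$ are bounded by $2L$, we obtain
\begin{equation}\label{cacc}
\int_{B_{r-\delta}}|hD(w-t)_+|^p\,dx\le C\Big(h^\alpha+\frac h\delta\Big)E(t,r)+Ch\,E(t,r)^{1-1/s}.
\end{equation}
If $x\in B_{r-2\delta}$ and $w(x)>t+\delta$, then $w(x+he)=2\Delta_{2h}u(x)-w(x)<t$. So $(w-t)_+$ drops by at least $\delta$ along $[x,x+he]$. It follows that $\delta^pE(t+\delta,r-2\delta)$ is at most the left hand side of \eqref{cacc}.

The numbers $E_i=E(t_0+i\delta,R-2i\delta)$ are nonincreasing. As long as $E_i\ge h^\beta$, for small $h$ they satisfy
\[
E_{i+1}\le Ch^{-p\kappa}\big(h^{\alpha-\kappa}+h^{1-\beta/s}\big)E_i\le h^\kappa E_i .
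\]
Hence $E_N\le h^\beta$ for a fixed integer $N>1+\beta/\kappa$.

The function $w$ is Lipschitz with constant $2L/h$. If $w>t_0+(N+1)\delta$ at some point of $B_{R-(2N+1)\delta}$, then $w>t_0+N\delta$ on a disc of radius $h\delta/(2L)$ around that point. This would give $E_N\ge ch^{2+2\kappa}>h^\beta$ for small $h$. So \eqref{step} holds.
\end{proof}

\subsection{Conclusion}

We prove Theorem \ref{thm2}. Fix $x_0\in\Omega$, and let $L\ge1$ bound $|u|$ and $|Du|$ near $x_0$. We may assume $s<\infty$. Put $A(x,\xi)=a(x,u(x),\xi)$ and $g=b(x,u,Du)$. For small $r$ the function $u_r(x)=(u(x_0+rx)-u(x_0))/r$ solves $\dv A_r(x,Du_r)=g_r$ in $B_4$, where
\[
A_r(x,\xi)=A(x_0+rx,\xi),\qquad\|g_r\|_{L^s(B_4)}\le Cr^{1-2/s}.
\]
The hypotheses of Lemma \ref{almost} thus hold uniformly in $r$.

Along a sequence $r\to0$, $u_r$ converges uniformly in $B_4$ to a Lipschitz function $v$. Let $\eta$ be a cut-off function. Testing with $\eta(u_r-v)$ gives $\int\eta A_r(x,Du_r)\cdot D(u_r-v)\,dx\to0$. By \eqref{holder} and weak convergence, also $\int\eta A_r(x,Dv)\cdot D(u_r-v)\,dx\to0$. Hence $Du_r\to Dv$ in $L^p_\loc$ by \eqref{monotone}, and $\dv A(x_0,Dv)=0$.

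By \eqref{gradient} and \eqref{monotone}, $v$ is a local minimizer for the strictly convex integrand $F(x_0,u(x_0),\cdot)$. By Theorem \ref{thm1} it is differentiable at $0$; let $z=Dv(0)$. A diagonal argument gives radii $r_i\to0$ such that $u_{r_i}\to z\cdot x$ uniformly in $B_4$. Lemma \ref{almost}, with $e=\pm e_1,\pm e_2$, now yields
\[
\limsup_{i\to\infty}\|Du-z\|_{L^\infty(B_{r_i}(x_0))}\le Ch^\kappa\qquad\text{for every }h\le h_0 .
\]
Therefore $\osc_{B_r(x_0)}Du\to0$ as $r\to0$. Since $x_0$ is arbitrary, $u\in C^1(\Omega)$. \qed

\end{document}
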